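\documentclass[reqno,11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ombar}{\overline{\Omega}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\ito}{\int_{t-1}^t\!\int_\Omega}
\newcommand{\na}{\nabla}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\Tmax}{T_{\max}}
\newcommand{\A}{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{The critical diffusion exponent in a chemotaxis-haptotaxis model with logistic source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

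\begin{abstract}
We study the Neumann problem for
\[
\left\{\begin{array}{l}
u_t=\na\cdot(D(u)\na u)-\chi\na\cdot(u\na v)-\xi\na\cdot(u\na w)+\mu u(1-u-w),\\
v_t=\Delta v-v+u,\\
w_t=-vw
\end{array}\right.
\]
in a smoothly bounded domain of $\R^n$, $n\ge3$, with $\chi,\xi,\mu>0$ and $D(u)\ge\delta u^{m-1}$. We show that global bounded solutions exist, however small $\mu$ is, if
\[
m>1\quad\text{and}\quad m\ge2-\tfrac4n .
\]
In the non-degenerate case they eventually obey a bound independent of $D$ and of the initial values of $u$ and $v$. The condition known so far for arbitrary $\mu>0$ was $m>\frac{2n}{n+2}$. The new range is optimal for this statement in every dimension $n\ge3$. For $m=1$ and small $\delta$ and $\mu/\chi$ we construct solutions blowing up in finite time, also for the fully parabolic Keller-Segel system with quadratic degradation obtained when $w\equiv0$. For $1<m<2-\frac4n$ we construct admissible diffusivities with arbitrarily large steady states.\\[0.2cm]
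{\bf Math Subject Classification (2020):} 35K59 (primary), 35B44, 35B45, 92C17\\
{\bf Keywords:} boundedness, blow-up, nonlinear diffusion, logistic source, chemotaxis, haptotaxis
\end{abstract}

\section{Introduction}
Tumour cells invade tissue by secreting enzymes that degrade the extracellular matrix. In the model of Chaplain and Lolas \cite{CL}, the cells (density $u$) grow logistically and move up the gradients of both the enzyme ($v$) and the matrix ($w$). With a density-dependent motility and without remodelling of the matrix, the model reads
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u_t=\na\cdot(D(u)\na u)-\chi\na\cdot(u\na v)-\xi\na\cdot(u\na w)+\mu u(1-u-w),&x\in\Om,\ t>0,\\
v_t=\Delta v-v+u,&x\in\Om,\ t>0,\\
w_t=-vw,&x\in\Om,\ t>0,\\
\partial_\nu u=\partial_\nu v=\partial_\nu w=0,&x\in\partial\Om,\ t>0,\\
(u,v,w)(\cdot,0)=(u_0,v_0,w_0),&x\in\Om.
\end{array}\right.
\end{equation}
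Throughout, $\Om\subset\R^n$ is a bounded domain with smooth boundary, $\chi,\xi,\mu>0$, and
\begin{equation}\label{data}
\left\{\begin{array}{l}
0\le u_0\in C^0(\Ombar),\quad u_0\not\equiv0,\qquad 0\le v_0\in W^{1,\infty}(\Om),\\
w_0\in C^{2+\alpha}(\Ombar)\text{ for some }\alpha>0,\quad \partial_\nu w_0=0,\quad\text{and }w_0>0\text{ in }\Ombar\text{ or }w_0\equiv0.
\end{array}\right.
\end{equation}
The diffusivity is only bounded from below: for some $\delta>0$ and $m\ge1$,
\begin{equation}\label{D1}
D\in C^2([0,\infty)),\qquad D(s)\ge\delta s^{m-1}\quad\text{for all }s>0 .
\end{equation}
It is called non-degenerate if moreover
\begin{equation}\label{D2}
D(0)>0 .
\end{equation}

Global solvability of \eqref{sys} for suitably large $m$ goes back to Tao and Winkler \cite{TW}. Li and Lankeit \cite{LL} proved boundedness for $m>2-\frac2n$ and $n\in\{2,3,4\}$, with a bound that is uniform in $D$; see also Wang \cite{Wang}. For $n=2$ this covers every $m>1$, so we only consider $n\ge3$. Zheng \cite{Z17} lowered the condition to $m>\frac{2n}{n+2}$; for $w\equiv0$ compare \cite{ZL}. Further improvements depend on the size of $\mu$ \cite{Jin,Z19,Z20}. They admit all $m>0$ if $\mu$ is large, but as $\mu\to0$ they do not go below $\frac{2n}{n+2}$, which equals $\frac65$ for $n=3$ and $\frac43$ for $n=4$.

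For linear diffusion and $w\equiv0$, large $\mu$ prevents blow-up \cite{Win,Jiang}. If the second equation is replaced by an elliptic one, blow-up in spite of quadratic degradation was found by Fuest \cite{Fuest} for $n\ge5$ and by Liu, Wang and Zhou \cite{LWZ} for $n=3$. For the fully parabolic system with small $\mu$, the occurrence of blow-up is listed as open in \cite{LL} and again in the recent work \cite{TZK}. This leads to two questions:
\begin{gather}
\text{For which $m$ are solutions of \eqref{sys} bounded regardless of the size of $\mu>0$?}\tag{Q1}\\
\text{Can a solution of the fully parabolic system \eqref{sys} blow up at all?}\tag{Q2}
\end{gather}
Our first result concerns (Q1).

\begin{thm}\label{T1}
Let $n\ge3$, $\chi,\xi,\mu,\delta>0$ and
\begin{equation}\label{m}
m>1,\qquad m\ge2-\frac4n .
\end{equation}
Given initial data as in \eqref{data}, there is $C>0$ such that for every $D$ with \eqref{D1} and \eqref{D2}, the classical solution of \eqref{sys} is global and
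\begin{equation}\label{bd}
\|u(\cdot,t)\|_{L^\infty(\Om)}+\|v(\cdot,t)\|_{W^{1,\infty}(\Om)}+\|w(\cdot,t)\|_{L^\infty(\Om)}\le C\qquad\text{for all }t>0 .
\end{equation}
Moreover, with $C_\infty$ depending only on $\Om,\chi,\xi,\mu,\delta,m$ and $w_0$,
\begin{equation}\label{ult}
\limsup_{t\to\infty}\big(\|u(\cdot,t)\|_{L^\infty(\Om)}+\|v(\cdot,t)\|_{W^{1,\infty}(\Om)}\big)\le C_\infty .
\end{equation}
\end{thm}

The uniformity in $D$ lets us include degenerate diffusion.

\begin{thm}\label{T2}
Let $n\ge3$ and $\chi,\xi,\mu,\delta>0$, and assume \eqref{data}, \eqref{D1} and \eqref{m}. Then \eqref{sys} has a global weak solution in the sense of Definition \ref{weak} which satisfies the bound in \eqref{bd} for a.e.\ $t>0$.
\end{thm}

Neither inequality in \eqref{m} can be relaxed. The first counterexample also answers (Q2).

\begin{thm}\label{T3}
Let $n\ge3$ and let $\Om$ be the unit ball. There is $\eta_0=\eta_0(n)>0$ such that the following holds if $D\equiv\delta\in(0,\eta_0]$, $\chi,\xi>0$ and $0<\mu\le\eta_0\chi$. For all radial $v_0,w_0$ as in \eqref{data} there is a nonempty set of positive functions $u_0$, open among the radial functions in $C^0(\Ombar)$, for which the solution of \eqref{sys} blows up at a finite time $T$, with
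\[
\limsup_{t\nearrow T}u(0,t)=\infty\qquad\text{and}\qquad\sup_{t<T}\,(T-t)\|u(\cdot,t)\|_{L^\infty(\Om)}<\infty .
\]
\end{thm}

\begin{thm}\label{T4}
Let $n\ge5$, $1<m<2-\frac4n$, $\chi,\xi>0$, and let $\Om$ be the unit ball. For all sufficiently small $\delta,\mu>0$ there are functions $D_j$, $j\in\mathbb N$, satisfying \eqref{D1} and \eqref{D2}, and smooth steady states $(u_j,v_j,0)$ of \eqref{sys} with $D=D_j$, such that $u_j,v_j>0$ and $u_j(0)\to\infty$.
\end{thm}

\begin{cor}
Let $n\ge3$ and $m\ge1$. The conclusion of Theorem \ref{T1} holds for all domains, parameters and data if and only if \eqref{m} holds. For $n\in\{3,4\}$, global classical solvability for all domains, parameters, data and $D$ with \eqref{D1} and \eqref{D2} is already equivalent to $m>1$.
\end{cor}

\begin{rem}
Two questions remain open. For $n\ge5$ and $1<m<2-\frac4n$, Theorem \ref{T4} disproves \eqref{ult}, but does not exhibit an individual unbounded solution. Theorem \ref{T3} requires the cells to diffuse much more slowly than the signal, so it does not cover $D\equiv1$. We also note that the results for large $\mu$ quoted above are not contained in Theorem \ref{T1}.
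\end{rem}

The main step towards Theorem \ref{T1} is a Morrey estimate for $u^2$ on parabolic cylinders (Lemma \ref{morrey}). It comes from a weight that is superharmonic up to a bounded error, which makes an upper bound for $D$ unnecessary, and that varies so slowly in space that any $\mu>0$ absorbs the taxis terms. We then use the pointwise potential estimate of Hedberg and Adams \cite{Hed,Ad}.

Theorem \ref{T3} perturbs the explicit self-similar solution of the parabolic-elliptic Keller-Segel system found by Brenner et al.\ \cite{BCKSV}. Its radial stability for $n=3$ was proved by Glogi\'c and Sch\"orkhuber \cite{GS}; see also \cite{CZ}. As they do, we use the averaged mass and factor out the time translation mode. We need another norm and all $n\ge3$, and replace their spectral analysis by a barrier. The parabolic-elliptic limit was used earlier in \cite{WWX} to obtain large, but finite, densities in a fully parabolic logistic model.

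Section \ref{s2} recalls known facts. Sections \ref{s3} to \ref{s6} contain the proofs of the four theorems, in the order stated.

\section{Preliminaries}\label{s2}
Let $G(x,y,t)=G(y,x,t)$ be the kernel of the Neumann heat semigroup $e^{t\Delta}$ in $\Om$.

\begin{lem}\label{heat}
There is $c=c(\Om)$ such that for $x,y\in\Ombar$ and $0<t\le1$,
\[
G(x,y,t)\ge c^{-1}t^{-\frac n2}e^{-\frac{c|x-y|^2}t},\qquad G(x,y,t)+\sqrt t\,|\na_xG(x,y,t)|\le ct^{-\frac n2}e^{-\frac{|x-y|^2}{ct}} .
\]
Moreover, $G+|\na_xG|\le c$ for $t\ge1$, and $\|e^{t\Delta}\varphi\|_{W^{1,\infty}(\Om)}\le c\|\varphi\|_{W^{1,\infty}(\Om)}$ for all $t>0$.
\end{lem}
\begin{proof}
The Gaussian bounds are classical; see \cite{Dav,Mora} for the upper bounds and \cite{CK} for the lower one. The rest follows from the semigroup property and the identity $\na e^{t\Delta}\varphi(x)=\io\na_xG(x,y,t)(\varphi(y)-\varphi(x))\,dy$.
\end{proof}

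Testing $z_t=\Delta z-z+f$, $\partial_\nu z=0$, by $z-\Delta z$ gives
\begin{equation}\label{energy}
\ddt\io(z^2+|\na z|^2)+\io(z^2+|\na z|^2)\le\io f^2 .
\end{equation}
The third equation in \eqref{sys} gives $w=w_0\exp(-\int_0^tv)$, whence
\begin{equation}\label{naw}
0\le w\le\|w_0\|_{L^\infty(\Om)},\qquad|\na w(x,t)|\le|\na w_0(x)|+\|w_0\|_{L^\infty(\Om)}\int_0^t|\na v(x,s)|\,ds .
\end{equation}

\begin{lem}\label{loc}
Assume \eqref{data}--\eqref{D2}. Then \eqref{sys} has a nonnegative classical solution with components in $C^0(\Ombar\times[0,\Tmax))\cap C^{2,1}(\Ombar\times(0,\Tmax))$, where either $\Tmax=\infty$ or $u$ is unbounded on $\Om\times(0,\Tmax)$. The solution is radial if $\Om$ and the data are. With $C_w$ depending only on $w_0$,
\begin{equation}\label{Dw}
-\Delta w\le C_w(1+v)\qquad\text{in }\Om\times(0,\Tmax).
\end{equation}
\end{lem}
\begin{proof}
Local existence is \cite[Lemma 2.1]{TW} in the form of \cite[Lemma 2.8]{LL}. The fixed point argument there also applies if $w_0\equiv0$, and within the class of radial functions. The solution extends as long as $u$, $v$, $\na v$ and $\na w$ stay bounded. By Lemma \ref{heat} and \eqref{naw}, on finite intervals a bound for $u$ implies the other three. Inequality \eqref{Dw} is trivial for $w_0\equiv0$ and is otherwise \cite[Lemma 2.2]{Tao}; see also \cite[Lemma 2.7]{LL}.
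\end{proof}

\section{A Morrey estimate and boundedness. Proof of Theorem \ref{T1}}\label{s3}
Assume the hypotheses of Theorem \ref{T1} and put $b:=\chi\na v+\xi\na w$. We use the inequality in \eqref{D1} only for $s\ge1$, so we may suppose that $m\le2$. All time intervals are tacitly intersected with $(0,\Tmax)$.

To obtain \eqref{bd} and \eqref{ult} together, we give each estimate in this section two readings.
\begin{itemize}
\item[(A)] We set $k:=4+2\|u_0\|_{L^\infty(\Om)}$. The estimate holds at all times in $(0,\Tmax)$, and $C$ depends only on $\Om,\chi,\xi,\mu,\delta,m,w_0,u_0,v_0$.
\item[(B)] We assume $\Tmax=\infty$ and set $k:=4$. The estimate holds at all sufficiently large times, the waiting time depending on the solution, and $C$ depends only on $\Om,\chi,\xi,\mu,\delta,m,w_0$.
\end{itemize}
In both readings $C$ may also depend on auxiliary parameters, but never on $D$. Constants denoted by $c$ or $c_*$ depend only on $\Om,\chi,\xi,\mu$.

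We often use the following consequence of variation of constants. If $y,f,g\ge0$ satisfy $y'+\lambda y+g\le f$ with a fixed $\lambda>0$ and $\int_{t-1}^tf\le C$, then $y(t)+\int_{t-1}^tg\le C$. In reading (A) this requires $y(0)\le C$; in reading (B) it does not.

\begin{lem}\label{basic}
We have $\io u\le\frac k2|\Om|$ and
\[
\ito u^2+\io\big(v^2+|\na v|^2+|\na w|^2\big)(\cdot,t)\le C .
\]
For $x_0\in\Ombar$ and $0<r\le1$,
\begin{equation}\label{cacc}
\int_{\Om\cap B_r(x_0)}|\na w|^2\le Cr^{n-2}+\int_{\Om\cap B_{2r}(x_0)}v^2 .
\end{equation}
\end{lem}
\begin{proof}
The bounds for $u$ follow from $\ddt\io u\le\mu\io u-\mu\io u^2$ and $(\io u)^2\le|\Om|\io u^2$. That for $v$ then follows from \eqref{energy}. For smooth $\zeta$, integration by parts, Young's inequality and \eqref{Dw} give
\[
\io\zeta^2|\na w|^2\le-2\io\zeta^2w\Delta w+4\io w^2|\na\zeta|^2\le\io\zeta^2v^2+C\io(\zeta^2+|\na\zeta|^2).
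\]
We take $\zeta\equiv1$ or a standard cutoff function.
\end{proof}

Although $D$ may grow arbitrarily fast, its primitive is integrable along the solution.

\begin{lem}\label{Psi}
Let $\Psi(s):=\int_k^{\max\{s,k\}}D$. Then $\ito\Psi(u)\le C$.
\end{lem}
\begin{proof}
Let $S:=\{s>k:\Psi(s)>s^2\}$ and
\[
P(s):=\int_{S\cap(0,s)}\frac D\Psi,\qquad L(s):=\int_0^sP,\qquad\psi(s):=\frac12\int_{S\cap(0,s)}\frac D{\sqrt\Psi}.
\]
These functions are locally Lipschitz and nondecreasing, and vanish on $[0,k]$. As $L(s)\le sP(s)$ and $k\ge2$, we have $P(u)u(1-u-w)\le-L(u)$. Testing the first equation by $P(u)$ therefore yields
\begin{align*}
\ddt\io L(u)+\mu\io L(u)+4\io|\na\psi(u)|^2&\le2\int_{\{u\in S\}}\frac u{\sqrt{\Psi(u)}}\,|b|\,|\na\psi(u)|\\
&\le2\io|\na\psi(u)|^2+\frac12\io|b|^2 .
\end{align*}
In reading (A), $L(u_0)=0$. Hence $\ito|\na\psi(u)|^2\le C$. By the mass bound, $\psi(u)$ vanishes on at least half of $\Om$, so Poincar\'e's inequality gives $\ito\psi(u)^2\le C$.

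It remains to note that $\sqrt{\Psi(s)}\le s+\psi(s)$. This is clear for $s\notin S$. If $s\in S$ and $s_*$ is the left endpoint of its component, then $\Psi(s_*)=s_*^2$ and $\sqrt{\Psi(s)}=s_*+\psi(s)-\psi(s_*)$.
\end{proof}

Let $r_j:=2^{-j}$ for $j\ge0$. Given $x_0\in\Ombar$ and $t_0\in(0,\Tmax)$, put
\[
B_j:=\Om\cap B_{r_j}(x_0),\qquad I_j:=(t_0-r_j^2,t_0),\qquad Q_j=Q_j(x_0,t_0):=B_j\times I_j,
\]
and, for $0<\sigma<n-2$,
\[
e_j:=\iint_{Q_j}u^2,\qquad g_j:=\sup_{t\in I_j}\int_{B_j}|b|^2,\qquad E:=\sum_{j\ge0}r_j^{-\sigma}e_j,\qquad\Gamma:=\sum_{j\ge0}r_j^{-\sigma}g_j .
\]
Here $E<\infty$ because $u$ is bounded up to time $t_0$, and $g_j\le C$ by Lemma \ref{basic}. No constant below depends on $(x_0,t_0)$.

\begin{lem}\label{drift}
We have $\Gamma\le C+cE$, where $c$ does not depend on $\sigma$. Moreover,
\begin{equation}\label{pot}
(v+|\na v|)(x,t)\le C+c\sum_{j\ge0}r_j^{-n-1}\iint_{Q_j(x,t)}u .
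\end{equation}
\end{lem}
\begin{proof}
With $t_-:=(t-1)_+$ we write
\begin{equation}\label{duh}
v(t)=e^{(t-t_-)(\Delta-1)}v(t_-)+\int_{t_-}^te^{(t-s)(\Delta-1)}u(s)\,ds .
\end{equation}
By Lemmata \ref{heat} and \ref{basic}, the first term is bounded by $C$ in $W^{1,\infty}(\Om)$. The kernel of the second term and its gradient are at most $c(|x-y|^2+t-s)^{-\frac{n+1}2}$. A decomposition into dyadic shells, with the mass bound used outside $Q_0(x,t)$, gives \eqref{pot}.

Now let $j\ge3$, $t\in I_j$ and $x\in B_{j-1}$. Write $v=v_1+v_2$, where $v_1$ is the contribution of $u\mathbf 1_{Q_{j-2}}$ to the integral in \eqref{duh}. By \eqref{energy}, $\|v_1(t)\|_{W^{1,2}(\Om)}^2\le e_{j-2}$. If $(y,s)\in Q_i\setminus Q_{i+1}$ with $i\le j-3$ and $s<t$, then $|x-y|^2+t-s\ge r_{i+2}^2$. Since $\iint_{Q_i}u\le cr_i^{(n+2)/2}e_i^{1/2}$, we obtain
\[
(|v_2|+|\na v_2|)(x,t)\le C+c\sum_{i\le j-3}r_i^{-\frac n2}e_i^{\frac12}\le C+c\Big(r_j^{-1}\sum_{i\le j}r_i^{1-n}e_i\Big)^{\frac12}.
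\]
We square, integrate over $B_{j-1}$ and use \eqref{cacc} to find
\[
g_j\le Cr_j^{n-2}+c\sum_{i\le j}\Big(\frac{r_j}{r_i}\Big)^{n-1}e_i .
\]
This also holds for $j\le2$. Multiplying by $r_j^{-\sigma}$ and summing proves the claim, because $\sigma<n-2$ and $\sum_{j\ge i}(r_j/r_i)^{n-1-\sigma}\le2$.
\end{proof}

The weight for the converse estimate is built from a substitute for $|x-x_0|^2$ that respects the boundary condition.

\begin{lem}\label{rho}
For $x_0\in\Ombar$ and $\eps\in(0,\frac12)$ there is $\varrho\in C^2(\Ombar)$ such that $\partial_\nu\varrho=0$ and
\[
c^{-1}\le\frac{\varrho(x)}{\eps+|x-x_0|^2}\le c,\qquad|\na\varrho|^2\le c\varrho,\qquad\frac n2\frac{|\na\varrho|^2}\varrho-\Delta\varrho\le c\varrho^{\frac n2}.
\]
\end{lem}
\begin{proof}
Let $\mathcal G(x):=\int_\eps^1G(x,x_0,s)\,ds$ and $d^2:=\eps+|x-x_0|^2$. Lemma \ref{heat} gives $\mathcal G\le cd^{2-n}$ and $|\na\mathcal G|\le cd^{1-n}$. Integrating only over $(d^2,2d^2)$ if $d^2\le\frac12$, and over $(\frac12,1)$ otherwise, we get $\mathcal G\ge c^{-1}d^{2-n}$. Also $\Delta\mathcal G=G(\cdot,x_0,1)-G(\cdot,x_0,\eps)\le c$. For $\varrho:=\mathcal G^{-2/(n-2)}$ these are the asserted inequalities.
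\end{proof}

\begin{lem}\label{morrey}
There is $a>1$, depending only on $\Om,\chi,\xi,\mu,m$, such that $m>2-\frac2a$ and
\[
r_j^{-n-2}\iint_{Q_j(x_0,t_0)}u\le Cr_j^{-a}\qquad\text{for all }j\ge0,\ x_0\in\Ombar .
\]
\end{lem}
\begin{proof}
\emph{Step 1: the weight.} Let $\eta\in[0,1)$, $\kappa\in[\frac14,1)$ and $K\ge1$ be such that $\sigma:=2(\eta+\kappa)<n-2$. With $\tau:=t_0-t\in[0,1]$ and $\varrho$ from Lemma \ref{rho}, define
\[
\omega:=(\tau+\varrho)^{-\eta}(K\tau+\varrho)^{-\kappa},\qquad\ell:=\frac\eta{\tau+\varrho}+\frac\kappa{K\tau+\varrho}.
\]
Below, $C$ may depend on $\eta,\kappa,K$, while $c$ does not. Neither depends on $\eps$. We have $\na\omega=-\omega\ell\na\varrho$, $\ell\le\frac\sigma{2\varrho}$ and $-\partial_\varrho\ell\le\frac\ell\varrho$. Since $\frac\sigma2+1<\frac n2$, Lemma \ref{rho} gives
\begin{equation}\label{super}
\Delta\omega\le\omega\ell\Big[\Big(\frac\sigma2+1\Big)\frac{|\na\varrho|^2}\varrho-\Delta\varrho\Big]\le C\varrho^{\frac{n-2-\sigma}2}\le C .
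\end{equation}
Furthermore, $\partial_\nu\omega=0$ and
\begin{equation}\label{om}
\omega\le(\tau+\varrho)^{-\frac\sigma2},\qquad0\le\omega_t\le\frac{2K\omega}{\tau+\varrho},\qquad\frac{|\na\omega|^2}\omega\le c\,\omega\Big(\frac{\eta^2}{\tau+\varrho}+\frac1{K\tau+\varrho}\Big).
\end{equation}

\emph{Step 2: testing.} Let $\vartheta(s):=\min\{(s-k)_+,1\}$, $H(s):=\int_0^s\vartheta$ and $\Phi(s):=\int_0^s\vartheta D$, so that $0\le H(s)\le s$ and $0\le\Phi\le\Psi$. Testing the first equation by $\vartheta(u)\omega$ gives
\begin{align*}
\ddt\io H(u)\omega={}&\io H(u)\omega_t+\io\Phi(u)\Delta\omega+\io\vartheta'(u)\big(u\,b\cdot\na u-D(u)|\na u|^2\big)\omega\\
&+\io\vartheta(u)u\,b\cdot\na\omega+\mu\io\vartheta(u)u(1-u-w)\omega .
\end{align*}
By Young's inequality, \eqref{super} and \eqref{om}, the five integrands on the right are at most
\[
\frac\mu8u^2\omega+\frac{C\omega}{(\tau+\varrho)^2},\quad C\Psi(u),\quad\frac{(k+1)^2}{4\delta}|b|^2\omega,\quad\frac\mu8u^2\omega+\frac2\mu|b|^2\frac{|\na\omega|^2}\omega,\quad-\frac\mu2u^2\omega+C\omega,
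\]
respectively. We integrate over $I_0$. The term at the left endpoint is at most $\io u(\cdot,t_0-1)$ if $t_0>1$. The case $t_0\le1$ only occurs in reading (A), where this term vanishes. The function $(\tau+|x-x_0|^2)^{-\sigma/2-2}$ is integrable because $\sigma+4<n+2$. Thus Lemma \ref{Psi} yields
\begin{equation}\label{test}
\int_{I_0}\io u^2\omega\le C+C\int_{I_0}\io|b|^2\omega+c\int_{I_0}\io|b|^2\frac{|\na\omega|^2}\omega .
\end{equation}

\emph{Step 3: dyadic decomposition.} The complement of $Q_0$ contributes at most $C$ to the right-hand side. On $Q_j\setminus Q_{j+1}$ we have $\tau+\varrho\ge c^{-1}r_j^2$ and $K\tau+\varrho\ge c^{-1}(K\tau+r_j^2)$. Hence there $\omega\le cr_j^{-\sigma}$ and
\[
\frac{|\na\omega|^2}\omega\le cr_j^{-2\eta}\Big(\eta^2r_j^{-2}(K\tau)^{-\kappa}+(K\tau+r_j^2)^{-\kappa-1}\Big).
\]
The integral of the last expression over $0<\tau<r_j^2$ is at most $cK^{-\kappa}\Theta r_j^{-\sigma}$, where
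\[
\Theta:=\frac{\eta^2}{1-\kappa}+K^{\kappa-1}.
\]
So the right-hand side of \eqref{test} is at most $C+C\sum_jr_j^{2-\sigma}g_j+cK^{-\kappa}\Theta\Gamma$.

On $Q_j$ we have $\omega\ge c^{-1}K^{-\kappa}(r_j^2+\eps)^{-\sigma/2}$. Hence the lower limit of the left-hand side as $\eps\to0$ is at least
\[
c^{-1}K^{-\kappa}\sum_jr_j^{-\sigma}(e_j-e_{j+1})\ge c^{-1}K^{-\kappa}(1-2^{-\sigma})E .
\]
Since $\sigma\ge\frac12$, Lemma \ref{drift} now gives
\begin{equation}\label{close}
E+\Gamma\le C+C\sum_jr_j^{2-\sigma}g_j+c_*\Theta\Gamma ,
\end{equation}
with $c_*$ independent of $\eta,\kappa,K$.

\emph{Step 4: choice of the parameters.} Put $a:=\frac{n+2-\sigma}2$. If $n\in\{3,4\}$, take $\eta=0$ and $\kappa<\frac{n-2}2$ so close to $\frac{n-2}2$ that $m>2-\frac2a$. This is possible since $m>1$ and $a\to2$ as $\kappa\to\frac{n-2}2$.

If $n\ge5$, take $\eta\in(0,1)$ with $2c_*\eta\le\frac14$, and $\kappa=1-\frac\eta2$. Then $\frac{\eta^2}{1-\kappa}=2\eta$, $\sigma=2+\eta<n-2$ and
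\[
2-\frac2a=2-\frac4{n-\eta}<2-\frac4n\le m .
\]
In both cases we then fix $K$ so large that $c_*\Theta\le\frac12$. The constant $C$ in \eqref{close} is now fixed, and we choose $J$ with $Cr_J^2\le\frac14$. The terms with $j\ge J$ contribute at most $\frac14\Gamma$, and the remaining ones are bounded since $g_j\le C$. As $\Gamma$ is finite, $E\le C$. Finally,
\[
\iint_{Q_j}u\le cr_j^{\frac{n+2}2}e_j^{\frac12}\le Cr_j^{n+2-a}.\qedhere
\]
\end{proof}

The Morrey bound improves the integrability that $\na v$ inherits from $u$.

\begin{lem}\label{hed}
If $q>1$ and $\ito u^q\le C$, then $\ito(v+|\na v|)^{\frac{qa}{a-1}}\le C$. If in addition $q>n+2$, then $\|v(\cdot,t)\|_{W^{1,\infty}(\Om)}\le C$.
\end{lem}
\begin{proof}
We argue as in \cite{Hed,Ad}. Let $\mathcal Mu(x,t):=\sup_jr_j^{-n-2}\iint_{Q_j(x,t)}u$. By \eqref{pot} and Lemma \ref{morrey},
\[
v+|\na v|\le C+C\sum_jr_j\min\{\mathcal Mu,r_j^{-a}\}\le C+C(\mathcal Mu)^{1-\frac1a},
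\]
as is seen by splitting the sum at $r_j=(\mathcal Mu)^{-1/a}$. The Hardy-Littlewood theorem for parabolic cylinders gives $\ito(\mathcal Mu)^q\le C\int_{t-2}^t\io u^q$. For the second claim, H\"older's inequality bounds the $j$-th term in \eqref{pot} by $Cr_j^{1-(n+2)/q}$.
\end{proof}

\begin{lem}\label{final}
We have $\|u(\cdot,t)\|_{L^\infty(\Om)}+\|v(\cdot,t)\|_{W^{1,\infty}(\Om)}\le C$.
\end{lem}
\begin{proof}
Let $Z:=\max\{u,1\}$ and, for $p>1$, $Y_p:=\io(Z^p-1-p(Z-1))\ge0$. Then $\io Z^p-Cp\le Y_p\le\io Z^p$. We test the first equation by $p(Z^{p-1}-1)$. We treat the chemotactic term by Young's inequality, and the haptotactic term, which equals $-\xi(p-1)\io Z^p\Delta w$, by \eqref{Dw}. With $C$ independent of $p$, this gives
\begin{equation}\label{Lp}
\begin{split}
Y_p'&+\frac{2\delta(p-1)}p\io|\na Z^{\frac p2}|^2+\mu p\io Z^{p+1}\\
&\le Cp^2\io Z^{p+1-m}|\na v|^2+Cp\io(1+v)Z^p+\mu p\io Z^2 .
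\end{split}
\end{equation}
As $m\le2$, Young's inequality turns this into
\[
Y_p'+Y_p+\frac\mu2\io Z^{p+1}\le C(p)+C(p)\io(v+|\na v|)^{\frac{2(p+1)}m}.
\]
Let $\gamma:=\frac{ma}{2(a-1)}$, so that $\gamma>1$ by Lemma \ref{morrey}. Suppose that $\ito u^q\le C$ for some $q\ge2$, and choose $p+1=\gamma q$. Then $\frac{2(p+1)}m=\frac{qa}{a-1}$, and Lemma \ref{hed} implies $\ito u^{\gamma q}\le C$. Starting from $q=2$, we reach some $q>n+2$ in finitely many steps. Lemma \ref{hed} then gives the bound for $v$.

Now \eqref{Lp} shows that $Y_p'+\delta\io|\na Z^{p/2}|^2\le Cp^2\io Z^p$ for all $p\ge2$, where neither $C$ nor the waiting time depends on $p$. We finish by Moser's iteration. Let
\[
p_i:=2\Big(1+\frac2n\Big)^i,\qquad J_i:=\big(t-\tfrac12-2^{-i-1},t\big),\qquad A_i:=k^{p_i}+\int_{J_i}\io Z^{p_i}.
\]
Multiply the differential inequality by a temporal cutoff of slope $2^{i+2}$ that equals $1$ on $J_{i+1}$. Since $p_i^2\le4^{i+1}$, and $Y_{p_i}(0)\le|\Om|k^{p_i}$ in reading (A), we get
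\[
\sup_{J_{i+1}}\io Z^{p_i}+\int_{J_{i+1}}\io|\na Z^{\frac{p_i}2}|^2\le C4^iA_i .
\]
The inequality $\io|f|^{2+4/n}\le c\|f\|_{W^{1,2}(\Om)}^2\|f\|_{L^2(\Om)}^{4/n}$ then yields $A_{i+1}\le(C4^iA_i)^{1+2/n}$. Since $A_0\le C$ and $\prod_i(C4^i)^{1/p_i}<\infty$, we have $\sup_iA_i^{1/p_i}\le C$. Hence $Z\le C$ on $\Om\times(t-\frac12,t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Reading (A) of Lemma \ref{final}, together with Lemma \ref{loc} and \eqref{naw}, gives $\Tmax=\infty$ and \eqref{bd}. Reading (B) then gives \eqref{ult}.
\end{proof}

\section{Passing to degenerate diffusion. Proof of Theorem \ref{T2}}\label{s4}
We use the approximation from \cite[Section 4]{LL}. The flux $D(u)\na u$ is understood as $\na P(u)$, where now $P(s):=\int_0^sD$.

\begin{defn}\label{weak}
A triple of nonnegative functions $u,v,w\in L^\infty_{loc}(\Ombar\times[0,\infty))$ is a global weak solution of \eqref{sys} if $P(u),v,w\in L^2_{loc}([0,\infty);W^{1,2}(\Om))$ and, for all $\varphi\in C_0^\infty(\Ombar\times[0,\infty))$,
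\begin{align*}
\iint u\varphi_t+\io u_0\varphi(\cdot,0)&=\iint\big(\na P(u)-\chi u\na v-\xi u\na w\big)\cdot\na\varphi-\mu\iint u(1-u-w)\varphi,\\
\iint v\varphi_t+\io v_0\varphi(\cdot,0)&=\iint\na v\cdot\na\varphi+\iint(v-u)\varphi,\\
\iint w\varphi_t+\io w_0\varphi(\cdot,0)&=\iint vw\varphi,
\end{align*}
the double integrals being taken over $\Om\times(0,\infty)$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{T2}]
For $\eps\in(0,1)$ the function $D_\eps:=D(\cdot+\eps)$ satisfies \eqref{D1} and \eqref{D2}. The corresponding solutions obey \eqref{bd} and Lemma \ref{basic} uniformly in $\eps$.

Fix $T>0$ and let $P_\eps(s):=\int_0^sD_\eps$. Testing by $P_\eps(u_\eps)$ bounds $\na P_\eps(u_\eps)$ in $L^2(\Om\times(0,T))$. Hence $u_{\eps t}$ is bounded in $L^2((0,T);(W^{1,2}(\Om))^*)$, and by \eqref{D1}, $u_\eps^m$ is bounded in $L^2((0,T);W^{1,2}(\Om))$. Since $|s-s'|^m\le|s^m-s'^m|$ for $s,s'\ge0$, the functions $u_\eps$ are bounded in $L^{2m}((0,T);W^{\frac1{2m},2m}(\Om))$.

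By the Aubin-Lions lemma \cite[Corollary 4]{Simon}, along some sequence $\eps\to0$ we have $u_\eps\to u$ a.e.\ and in $L^2(\Om\times(0,T))$, for all $T$. By \eqref{energy}, $v_\eps\to v$ in $C^0([0,T];W^{1,2}(\Om))$. The explicit formula for $w_\eps$ gives $w_\eps\to w$ in $L^2$, and then $\na w_\eps\rightharpoonup\na w$ in $L^2$. Finally, $P_\eps(u_\eps)\to P(u)$ boundedly a.e., so that $\na P_\eps(u_\eps)\rightharpoonup\na P(u)$ in $L^2$. We can thus pass to the limit in the three identities and in \eqref{bd}.
\end{proof}

\section{Blow-up for linear diffusion. Proof of Theorem \ref{T3}}\label{s5}
The notation and conventions of Section \ref{s3} are no longer in force. All functions in this section are radial. We write $r=|y|$, $\jb y:=(1+r^2)^{1/2}$ and $\Delta_N:=\partial_r^2+\frac{N-1}r\partial_r$. Fix
\[
\beta:=(n+1)^{-2},\qquad\gamma:=2-2\beta\in(1,2),\qquad d:=2(n-2),
\]
and for $\theta>0$ put
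\[
h=h_\theta:=r^2+d\theta,\qquad U_\theta:=(n+r\partial_r)\frac4h=\frac{4n}h-\frac{8r^2}{h^2},\qquad W_\theta:=\theta^{-\beta}(\theta+r^2)^{\beta-1}.
\]
Then $0<U_\theta\le4n/h$, $U_1(0)>2$ and $W_1=\jb y^{-\gamma}$, and $W_\theta$ decreases in $\theta$. We have $U_{\lambda\theta}(\sqrt\lambda\,y)=\lambda^{-1}U_\theta(y)$, and likewise for $W$.

Let $X$ be the space of radial functions on $\R^n$ with $\|f\|_X:=\|f/W_1\|_{L^\infty}<\infty$, and let $\A f(y):=\int_0^1f(\rho y)\rho^{n-1}d\rho$. Then $\na\cdot(y\A f)=(n+r\partial_r)\A f=f$, and $\A$ is bounded on $X$ because $\gamma<n$. The radial parabolic-elliptic Keller-Segel equation is
\begin{equation}\label{PE}
F_s=\Delta F+\na\cdot(yF\A F)\qquad\text{in }\R^n .
\end{equation}
For $q=\A F$ it becomes $q_s=\Delta_{n+2}q+q(nq+rq_r)$. This equation is solved by $q=4/h_{1-s}$, so that $U_{1-s}$ solves \eqref{PE}. This is the solution from \cite{BCKSV}.

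Since $\gamma>1$, the heat semigroup of $\R^n$ satisfies, for $0<s\le1$,
\begin{equation}\label{bil}
\|e^{s\Delta}f\|_X\le C\|f\|_X,\qquad\|e^{s\Delta}\na\cdot(yf\A g)\|_X\le Cs^{-\frac12}\|f\|_X\|g\|_X .
\end{equation}
By the contraction principle, \eqref{PE} is therefore locally uniquely solvable in the class of mild solutions bounded in $X$. Its linearization at $U_{1-s}$ is uniquely solvable on $[0,1)$. These solutions are smooth for $s>0$ by interior parabolic regularity, as $\A$ is bounded on the H\"older spaces over balls centred at $0$. In the next two lemmata $C$ depends only on $n$, and $C_\theta$ only on $n$ and $\theta$.

\begin{lem}\label{lin}
Let $f$ solve the linearization of \eqref{PE} at $U_{1-s}$, with $\|f(0)\|_X\le1$. For each $\theta\in(0,\frac12]$ there is $\kappa\in\R$ such that $|\kappa|\le C_\theta$ and
\[
|f(1-\theta)-\kappa\,\partial_\theta U_\theta|\le C\theta^{\frac\beta2}W_\theta .
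\]
\end{lem}
\begin{proof}
Write $\theta=1-s$ and $h=h_{1-s}$. The function $g=\A f$ solves
\[
g_s=\Delta_{n+2}g+\frac4h(ng+rg_r)+U_{1-s}\,g .
\]
So does $h^{-2}$, which is a multiple of $\partial_s(4/h)$. Hence $\zeta:=h^2g$ solves $\zeta_s=\Delta_{n+2}\zeta-\frac{4r}h\zeta_r$. Therefore $p:=\zeta_r/r$, regarded as a smooth radial function on $\R^{n+4}$, satisfies
\[
\mathcal Lp:=p_s-\Delta_{n+4}p+\frac{4r}hp_r+\frac{8d\theta}{h^2}p=0 .
\]
For $\bar p:=\theta^{-\beta/2}h^\beta$ we compute, using $d\ge2$ and $(n+1)\beta=\sqrt\beta$,
\[
\frac{\mathcal L\bar p}{\bar p}=\frac\beta{2\theta}-\frac{4(n+1)\beta}h+\frac{4\beta(3-\beta)r^2}{h^2}+\frac{8d\theta}{h^2}\ge\frac\beta{2\theta}+\frac{16\theta}{h^2}-\frac{4\sqrt\beta}h\ge0 .
\]
We have $r^2p=h^2(f-ng)+4r^2hg$. Using this for $r\ge1$ and interior estimates for $r\le1$, we see that $|p|\le C\bar p$ at $s=\frac12$, and that $|p|\jb y^{-2\beta}$ is bounded locally uniformly in $s\in[\frac12,1)$. The lower order coefficients of $\mathcal L$ are bounded on compact subintervals of $[\frac12,1)$. The comparison principle thus gives $|p|\le C\bar p$ for all $s\in[\frac12,1)$. Consequently,
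\[
|\zeta(r,s)-\zeta(0,s)|+|r\zeta_r(r,s)|\le C\theta^{-\frac\beta2}h^{1+\beta}.
\]
Now $f=(n+r\partial_r)(h^{-2}\zeta)$ and $\partial_\theta U_\theta=-4d(n+r\partial_r)h^{-2}$. The claim follows with $\kappa=-\zeta(0,1-\theta)/(4d)$.
\end{proof}

Let $G_R$ be the Neumann heat kernel of the ball $B_R$. By Lemma \ref{heat} for the unit ball, scaling, and $\jb y\le2\jb z\jb{y-z}$, there is $c_0=c_0(n)\ge1$ such that
\begin{equation}\label{GR}
\int_{B_R}\big(G_R+\sqrt s\,|\na_zG_R|\big)(y,z,s)\,\jb z^{-l}dz\le c_0\jb y^{-l}\qquad(R\ge1,\ 0<s\le1,\ 0\le l\le3).
\end{equation}

\begin{lem}\label{nonlin}
There are $\theta\in(0,\frac14]$ with $2c_0(2\theta)^\beta\le1$ and $\eps\in(0,\frac12]$, both depending only on $n$, with the following property. If $\|F_0-U_1\|_X\le\eps$, the solution of \eqref{PE} with $F(0)=F_0$ exists on $[0,1-\theta]$ and satisfies $\|F(s)-U_{1-s}\|_X\le1$ there. Moreover, for some $\theta'\in[\frac\theta2,2\theta]$,
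\[
|F(1-\theta)-U_{\theta'}|\le\frac\eps2W_{\theta'} .
\]
\end{lem}
\begin{proof}
Let $f$ solve the linearized equation with $f(0)=F_0-U_1$. By \eqref{bil}, $e:=F-U_{1-s}-f$ satisfies
\[
\|e(s)\|_X\le C_\theta\int_0^s(s-s')^{-\frac12}\big(\|e\|_X+\|f+e\|_X^2\big)(s')\,ds'
\]
for $s\le1-\theta$, as long as $F$ exists, and $\|f(s)\|_X\le C_\theta\eps$. If $\eps$ is small in terms of $\theta$, the singular Gronwall inequality and continuation show that $F$ exists on $[0,1-\theta]$, with $\|e\|_X\le C_\theta\eps^2$.

Lemma \ref{lin} provides $\kappa$ with $|\kappa|\le C_\theta\eps$ and $|f(1-\theta)-\kappa\partial_\theta U_\theta|\le C\eps\theta^{\beta/2}W_\theta$. Put $\theta':=\theta+\kappa$. For small $\eps$ we have $\theta'\in[\frac\theta2,2\theta]$ and $\|U_{\theta'}-U_\theta-\kappa\partial_\theta U_\theta\|_X\le C_\theta\eps^2$. Altogether,
\[
|F(1-\theta)-U_{\theta'}|\le\big(C\theta^{\frac\beta2}+C_\theta\eps\big)\eps W_{\theta'} .
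\]
We choose first $\theta$ and then $\eps$ small.
\end{proof}

From now on $\theta$ and $\eps$ are fixed, and
\[
M:=3+c_0(4n+1)+\sup_{0\le s\le1-\theta}\|U_{1-s}\|_X .
\]
The factor $\frac12$ in Lemma \ref{nonlin} leaves room for all the terms by which \eqref{sys} differs from \eqref{PE}.

\begin{lem}\label{pert}
For each $\Lambda>0$ there is $\eta\in(0,1)$ with the following property. Let $0<S\le1-\theta$ and $0<\delta,\lambda,R^{-1}\le\eta$. Let $F\in C^0(\overline{B_R}\times[0,S])$, the functions $V,g$ and the vector field $B$ be radial, and let
\[
F_s=\Delta F-\na\cdot(FB)+gF,\qquad\delta(V_s+\lambda V)=\Delta V+F
\]
hold classically in $\overline{B_R}\times(0,S]$, with $\partial_\nu F=B\cdot\nu=0$. Assume that
\begin{equation}\label{hyp}
\begin{gathered}
|F(0)-U_1|\le\eps W_1,\qquad0\le F\le MW_1,\\
|\na V|\le\Lambda\jb y^{1-\gamma}+\eta,\qquad|B-\na V|\le\eta,\qquad|g|\le\eta .
\end{gathered}
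\end{equation}
Then $F\le(M-1)W_1$ on $[0,S]$. If $S=1-\theta$, then also $|F(S)-U_{\theta'}|\le\eps W_{\theta'}$ in $B_R$ for some $\theta'\in[\frac\theta2,2\theta]$.
\end{lem}
\begin{proof}
\emph{Step 1: small $s$ and large $|y|$.} Let $\eta\le\frac\eps{10M}$. Duhamel's formula and \eqref{GR} give
\[
F(y,s)\le c_0\Big(\eps+4n\jb y^{-2\beta}+2M\Lambda\sqrt s\,\jb y^{1-\gamma}+5M\eta\Big)W_1(y).
\]
Hence there is $s_0\in(0,1-\theta)$, depending only on $n$ and $\Lambda$, such that $F\le(M-1)W_1$ for $s\le s_0$. Since $U_{\theta'}\le4n|y|^{-2}$, there is also $L=L(n,\Lambda)$ such that for $|y|\ge L$ both $F$ and $U_{\theta'}$ lie in $[0,2c_0\eps W_1]$. For such $y$ and every $\theta'\le2\theta$, we thus have $F\le(M-1)W_1$ and
\[
|F-U_{\theta'}|\le2c_0\eps W_1\le2c_0(2\theta)^\beta\eps W_{\theta'}\le\eps W_{\theta'} .
\]

\emph{Step 2: compactness.} Suppose that there are counterexamples $F_j,V_j,\dots$ with $\eta_j\to0$. By Step 1, $S_j\ge s_0$. Extend $F_j$ by $F_j(\cdot,S_j)$ for $s>S_j$. Since $F_j$, $B_j$ and $g_j$ are uniformly bounded, the interior H\"older estimates of \cite[Chapter III, \S10]{LSU} apply. Along a subsequence, $S_j\to S$ and $F_j\to F$ locally uniformly in $\R^n\times(0,1]$. Also $F_j(0)\to F_0$ and $\na V_j\to Z$ weakly-$*$ in $L^\infty$, after extension by zero. Here $\|F_0-U_1\|_X\le\eps$, $0\le F\le MW_1$, and $Z$ is a bounded radial field.

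Taking the gradient of the equation for $V_j$ and letting $j\to\infty$ gives $\na(\na\cdot Z+F)=0$ in the sense of distributions on $\R^n\times(0,S)$. So the bounded, curl-free field $Z+y\A F$ is harmonic in $y$. It is therefore constant in $y$, and being radial it vanishes.

Since $F_jB_j\to FZ$ weakly-$*$, the limit $F$ is a bounded distributional solution of \eqref{PE} on $(0,S)$ with initial value $F_0$. By uniqueness of bounded solutions of the heat equation it is a mild solution, and hence the solution from Lemma \ref{nonlin}. Thus $F\le(M-2)W_1$, and if $S=1-\theta$, then $|F(S)-U_{\theta'}|\le\frac\eps2W_{\theta'}$ for some admissible $\theta'$. By uniform convergence on $\overline{B_L}\times[s_0,1]$ and Step 1, $F_j$ satisfies both conclusions for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1: rescaling.} Let $0<\lambda\le\lambda_0\le1$ and $t_*\ge0$. In the variables $y=x/\sqrt{\delta\lambda}$ and $s=(t-t_*)/\lambda$, the functions
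\[
F=\chi\lambda u,\qquad V=\frac\chi\delta v,\qquad B=\sqrt{\frac\lambda\delta}\,\na_x(\chi v+\xi w),\qquad g=\mu\lambda(1-w)-\frac\mu\chi F
\]
solve the equations of Lemma \ref{pert}, with $R=(\delta\lambda)^{-1/2}$. Suppose that for some $t'\le2\lambda_0$,
\begin{equation}\label{past}
\chi u(x,t)\le MW_\lambda(x/\sqrt\delta)\qquad\text{for all }x\in\Om,\ t\in[0,t'].
\end{equation}
This says that $F\le MW_1$ during the whole past. Lemma \ref{heat} gives $\int_0^\infty e^{-t}|\na_xG(x,z,t)|\,dt\le c(n)|x-z|^{1-n}$. As $1<\gamma<n$, we also have $\int_{\R^n}|y-z|^{1-n}\jb z^{-\gamma}dz\le c(n)\jb y^{1-\gamma}$. Duhamel's formula for $v$, started at $t=0$, therefore shows that on $[0,t']$
\[
|\na_yV|\le\Lambda\jb y^{1-\gamma}+C'\sqrt{\lambda_0},
\]
where $\Lambda$ depends only on $n$. Here and below, $C'$ may depend on $n,\delta,\chi,\xi,\mu,v_0,w_0$, but not on $u_0$, $\lambda$, $\lambda_0$ or $t_*$. By \eqref{naw} and $t'\le2\lambda_0$, also
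\[
|B-\na_yV|\le C'\sqrt{\lambda_0},\qquad|g|\le C'\lambda_0+M\frac\mu\chi .
\]
Let $\eta$ correspond to this $\Lambda$ in Lemma \ref{pert}, and put $\eta_0:=\frac\eta{2M}$. Given $\delta\le\eta_0$ and $\mu\le\eta_0\chi$, fix $\lambda_0\le\eta$ so small that $C'\sqrt{\lambda_0}\le\frac\eta2$. Then \eqref{past} implies all conditions in \eqref{hyp} except the first.

\emph{Step 2: iteration.} Let $u_0$ be positive and radial, with
\[
|\chi u_0(x)-U_{\lambda_0}(x/\sqrt\delta)|<\eps W_{\lambda_0}(x/\sqrt\delta)\qquad\text{in }\Ombar .
\]
These conditions define a nonempty open set. Starting from $t_0=0$, we construct $t_j<\Tmax$ and $\lambda_j>0$ such that $t_j+2\lambda_j$ is nonincreasing, \eqref{past} holds with $(\lambda,t')=(\lambda_j,t_j)$, and
\begin{equation}\label{ind}
|\chi u(x,t_j)-U_{\lambda_j}(x/\sqrt\delta)|\le\eps W_{\lambda_j}(x/\sqrt\delta)\qquad\text{in }\Om .
\end{equation}
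This is true for $j=0$. Given $(t_j,\lambda_j)$, rescale with $t_*=t_j$ and $\lambda=\lambda_j$. Then \eqref{ind} is the first condition in \eqref{hyp}, and $F(0)\le(M-1)W_1$. As long as $F\le MW_1$ and $s\le1-\theta$, Lemma \ref{pert} improves this bound to $F\le(M-1)W_1$. By continuity and Lemma \ref{loc}, the solution exists and satisfies \eqref{past} up to the time $t_{j+1}:=t_j+(1-\theta)\lambda_j<\Tmax$.

With $\theta'$ from Lemma \ref{pert}, put $\lambda_{j+1}:=\theta'\lambda_j\le\frac12\lambda_j$. Then $t_{j+1}+2\lambda_{j+1}\le t_j+2\lambda_j$, and \eqref{ind} holds for $j+1$ by scaling. So does \eqref{past}, because $W_{\lambda_j}\le W_{\lambda_{j+1}}$.

The times $t_j$ increase to some $T$ with $T\le t_j+2\lambda_j$ for all $j$. By \eqref{ind}, $\chi u(0,t_j)\ge\lambda_j^{-1}\to\infty$, so $T=\Tmax$. For $t\in[t_j,t_{j+1}]$ we have $\chi u\le M/\lambda_j\le2M/(T-t)$.
\end{proof}

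\section{Large steady states. Proof of Theorem \ref{T4}}\label{s6}
We prescribe the profile of $u$ near the origin and read off $D$ from the equation. A fixed point argument near $\partial\Om$ makes $D$ smooth at the minimum of $u$.

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\alpha:=\frac1{2-m}$. The assumption on $m$ means that $1<\alpha<\frac n4$. For $\eps\in(0,1)$ put $h:=\eps+r^2$, where $r=|x|$. Fix a smooth $\psi:[0,1]\to[0,1]$ with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[\frac34,1]$. Let
\[
\mathcal K:=\{g\in C^0([\tfrac14,1]):0\le g\le1-r\}.
\]
The constants implicit in $\lesssim$ and $\simeq$ below do not depend on $\eps$, on $g\in\mathcal K$ or on $\mu$. For $g\in\mathcal K$ define
\[
-\varphi_r=\psi rh^{-\alpha-1}+(1-\psi)g,\quad\varphi(1)=1,\qquad A:=\frac{\io\varphi}{\io\varphi^2},\qquad u:=A\varphi .
\]
Then $\varphi\simeq h^{-\alpha}$, and $A\simeq1$ because $4\alpha<n$. Since $\io(u^2-u)=0$ and $h(\rho r)\ge\rho^2h(r)$ for $0\le\rho\le1$,
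\[
J(r):=r^{1-n}\int_0^r(u^2-u)\rho^{n-1}d\rho\qquad\text{satisfies}\qquad|J|\lesssim r(1-r)h^{-2\alpha}.
\]

Let $v>0$ solve $-\Delta v+v=u$ with $\partial_\nu v=0$. Then $Q:=-v_r/r$ solves
\[
-\Delta_{n+2}Q+Q=-\frac{u_r}r\gtrsim\psi h^{-\alpha-1}\gtrsim\psi,\qquad Q(1)=0 .
\]
The maximum principle and Hopf's lemma give $Q\gtrsim1-r$. Since $(1-\Delta_{n+2})h^{-\alpha}\lesssim h^{-\alpha-1}$, comparison also gives $Q\gtrsim h^{-\alpha}-h(\frac12)^{-\alpha}$ on $[0,\frac12]$. Together,
\[
-v_r\gtrsim r(1-r)h^{-\alpha}\qquad\text{on }[0,1].
\]
In particular $v$ decreases, and $\io v=\io u\lesssim1$ shows that $v\lesssim1$ on $[\frac14,1]$. Hence $-v_r=r^{1-n}\int_r^1(v-u)\rho^{n-1}d\rho\lesssim1-r$ there.

For all sufficiently small $\mu$, the function $N:=-\chi uv_r-\mu J$ therefore satisfies
\[
N\gtrsim r(1-r)h^{-2\alpha}\quad\text{on }[0,1],\qquad N\le c_1(1-r)\quad\text{on }[\tfrac14,1],
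\]
with $c_1$ independent of $\eps$, $g$ and $\mu$. The map $g\mapsto N/c_1$ takes $\mathcal K$ continuously into a subset of $\mathcal K$ that is bounded in $C^1$. By Schauder's theorem it has a fixed point, which is smooth by bootstrapping. We use this $g$ from now on.

On $(0,1)$ we have $0<-u_r\lesssim r(1-r)h^{-\alpha-1}$. We may thus define $D$ on $(u(1),u(0))$ by
\[
D(u(r)):=\frac{N(r)}{-u_r(r)}\gtrsim h^{1-\alpha}\simeq u^{m-1}.
\]
On $[\frac34,1)$ the quotient equals the constant $c_1/A$. Near $r=0$ both the quotient and $u$ are smooth functions of $r^2$, and $\frac{du}{d(r^2)}\ne0$. Hence $D$ is smooth on $[u(1),u(0)]$. It satisfies $D(s)\ge2\delta s^{m-1}$ there for all $\delta$ below a threshold independent of $\eps$, so it has an extension satisfying \eqref{D1} and \eqref{D2}.

By construction $D(u)u_r-\chi uv_r=\mu J$ and $u_r(1)=0$. Thus $(u,v,0)$ is a steady state of \eqref{sys}, and $u(0)\simeq\eps^{-\alpha}\to\infty$ as $\eps\to0$.
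\end{proof}

\end{document}
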